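\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}[1]{[\![#1]\!]}

\begin{document}
\title[Peaks and thick points in the critical dimension]{Peaks and thick points of Fleming-Viot and Dawson-Watanabe processes in the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The height and the number of the peaks of a neutral population are determined when the motion is planar Brownian motion or the Cauchy process on the line. For Fleming-Viot processes with slowly growing populations, we find the long-time extremes and level sets of the population density. For planar super-Brownian motion, we find the largest mass of a small disc and the dimension spectrum of the thick points. For critical branching random walk on $\ZZ^2$, we show that the largest number of particles at one site is asymptotic to an explicit multiple of $\log^2n$. We also obtain the second-order term of the maximum for the measure-valued processes. In the plane its coefficient contains $\log(4/3)$, and it differs from those of the Gaussian free field and of Brownian occupation measure.
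\end{abstract}
\maketitle

\section{Introduction}

Let $X=(X_t,t\ge0)$ be the Fleming-Viot process on $\RR^d$ with motion generator $A=-(-\Delta)^{\alpha/2}$ and sampling rate $1/\phi(t)$, where $\phi$ is positive and continuous. Thus $X$ is a continuous process of probability measures and, for $f\in C_b^2$, the process $X_t(f)-\int_0^tX_s(Af)\dd s$ is a martingale with quadratic variation
\[
\int_0^t\big[X_s(f^2)-X_s(f)^2\big]\frac{\dd s}{\phi(s)}.
\]
The Dawson-Watanabe process $W$ is defined in the same way, with finite measures and quadratic variation $\int_0^tW_s(f^2)\dd s$. By Etheridge and March \cite{EM} and Perkins \cite{Pe92}, $\phi(t)X_t$ is $W$ conditioned to have total mass $\phi$. It therefore describes a population of prescribed size.

Kouritzin and L\^e \cite{KL} asked how this population is distributed at large times. Continuing work on supercritical branching \cite{AH,KR}, they showed that fast growth makes it locally uniform. If $\int^\infty s^{d/\alpha+1+\eps}\phi(s)^{-1}\dd s<\infty$ and $X_0$ has a moment of some positive order, then $t^{d/\alpha}X_t$ converges almost surely to a multiple of Lebesgue measure. When growth is slow, resampling creates clumps, and the question becomes how high and how numerous these are. We answer it in the critical dimension $d=\alpha$. This includes Brownian motion in the plane, and it is the case in which all spatial scales contribute equally.

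By scaling, the same question concerns the fine structure of super-Brownian motion at a fixed time, and in that form it is older. In the plane, Le Gall and Perkins \cite{LGP} described the mass near a typical point. Uniform upper bounds on the mass of a disc, by $r^2$ times a power of $\log(1/r)$, go back to Barlow, Evans and Perkins \cite{BEP}; see also \cite[Section III.3]{Pe02}. Blath and M\"orters \cite{BM} found the spectrum of thick points in dimensions $d\ge3$. To our knowledge the planar spectrum and the exact maximum were unknown. For critical branching random walk on $\ZZ^2$ conditioned on survival, Lalley and Zheng \cite{LZ} proved that the largest number of particles at one site is $O(\log^2n)$, without a matching lower bound. The corresponding problems for a single planar path were solved by Dembo, Peres, Rosen and Zeitouni \cite{DPRZ}. Berestycki, Hutchcroft and Jego \cite{BHJ} treated the time-integrated occupation measure of critical branching Brownian motion in dimension four.

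\subsection{Statement of Main Results}
From now on $d=\alpha\in\{1,2\}$, and initial measures are deterministic and nonzero. For a function $g$ on $\RR^d$, put
\[
g_\tau(y)=\tau^{-1}g(\tau^{-1/d}y),\qquad g^x_\tau=g_\tau(\cdot-x).
\]
The transition density of the motion is $p_\tau$, where $p(x)=1/(\pi(1+x^2))$ if $d=1$ and $p(x)=(4\pi)^{-1}e^{-|x|^2/4}$ if $d=2$. Set
\[
c_*=p(0)/4,
\]
and write $|\cdot|$ for the volume of a set. Our first result describes a slowly growing population at large times.

\begin{theorem}\label{t:long}
Let $\phi$ be regularly varying, with $\phi(t)\to\infty$ and $\phi(t)/(t\log^2t)\to\lambda\in[0,\infty)$. Let $f\ge0$ be bounded, compactly supported and a.e.\ continuous, with $\int f=1$. Put
\[
L=\log(\phi(t)\wedge t),\qquad D_t(x)=\frac{\phi(t)X_t(f(\cdot-x))}{c_*L^2}.
\]
Let $O$ be $\RR^d$ or, if $\lambda>0$, any open ball. Let $m_+$ and $m_-$ be the supremum and infimum of $\lambda p/c_*$ on $O$. The following limits hold in probability as $t\to\infty$.

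\textup{(i)} $\sup_{t^{1/d}O}\sqrt{D_t}\to\sqrt{m_+}+1$. If $0<\sqrt a-\sqrt{m_+}<1$, then
\[
L^{-1}\log\big|\{x\in t^{1/d}O:D_t(x)\ge a\}\big|\to1-(\sqrt a-\sqrt{m_+})^2.
\]

\textup{(ii)} If $O$ is a ball, $\inf_{t^{1/d}O}\sqrt{D_t}\to(\sqrt{m_-}-1)_+$. If moreover $a>0$ and $0<\sqrt{m_-}-\sqrt a<1$, then
\[
L^{-1}\log\big|\{x\in t^{1/d}O:D_t(x)\le a\}\big|\to1-(\sqrt{m_-}-\sqrt a)^2.
\]
\end{theorem}

For example, if $\phi(t)\le t$, the highest density is $(c_*+o(1))\log^2\phi(t)$. The second result gives the thick points at a fixed time.

\begin{theorem}\label{t:thick}
Fix $t>0$, and let $\mu$ be $W_t$ or $\phi(t)X_t$. Put
\[
\Theta(x,r)=\frac{\mu(B(x,r))}{c_*|B(x,r)|\,(d\log r)^2}.
\]
Almost surely on $\{\mu\ne0\}$, $\lim_{r\downarrow0}\sup_x\Theta(x,r)=1$. For each $a\in(0,1)$, almost surely on $\{\mu\ne0\}$,
\[
\dim_H\Big\{x:\lim_{r\downarrow0}\Theta(x,r)=a\Big\}
=\dim_H\Big\{x:\limsup_{r\downarrow0}\Theta(x,r)\ge a\Big\}=d(1-a).
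\]
\end{theorem}

For planar super-Brownian motion with generator $\frac12\Delta$ and branching rate $1$, the largest mass of a disc of radius $r$ is thus asymptotic to $\frac12r^2\log^2r$. The points with mass asymptotic to $ar^2\log^2r$, where $0<a<1/2$, form a set of dimension $2-4a$.

The third result identifies the next term of the maximum. Put
\[
\nu_1=\tfrac12,\qquad \nu_2=\log\tfrac43.
\]

\begin{theorem}\label{t:second}
Consider either of the following situations.

\textup{(i)} $\phi(t)=(1+t)^\beta$ with $0<\beta\le1$, $t\to\infty$, $L=\log\phi(t)$ and $c_*H^2=\sup_x\phi(t)X_t(p_1^x)$.

\textup{(ii)} $t$ is fixed, $\tau\downarrow0$, $L=\log(1/\tau)$ and $c_*H^2=\sup_x\mu(p_\tau^x)$. Here $\mu$ is $W_t$ conditioned to be nonzero, or $X_t$ with $\phi\equiv1$.

\noindent Then, with $H\ge0$ and an error term that tends to zero in probability,
\[
H=L-(1-\nu_d+o(1))\log L.
\]
\end{theorem}

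In the same normalization, the coefficient of $\log L$ is $-3/4$ for branching Brownian motion \cite{Br} and log-correlated Gaussian fields. It is $-1$ for the occupation measure of planar Brownian motion \cite{Ros}. We do not prove tightness of the centred maximum.

The last result concerns particles. Start with one particle at the origin of $\ZZ^2$. Each particle has a random number of children, with mean $1$, variance $\eta>0$ and a finite exponential moment. Each child takes an independent step of a symmetric, irreducible, aperiodic, finite-range random walk with covariance matrix $\Sigma$. Let $U_n(x)$ count the particles of generation $n$ at $x$.

\begin{theorem}\label{t:brw}
Put $c_{\eta,\Sigma}=\eta/(8\pi\sqrt{\det\Sigma})$. Conditionally on survival to generation $n$,
\[
\frac{\max_xU_n(x)}{\log^2n}\to c_{\eta,\Sigma},\qquad
\frac{\log\#\{x:U_n(x)\ge a\,c_{\eta,\Sigma}\log^2n\}}{\log n}\to1-a\quad(0<a<1)
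\]
in probability.
\end{theorem}

\subsection{Explanation of the Constants}
This subsection is heuristic. As in \cite{KL}, we work with the martingales of the Green function representation. Let $c_*Z_u(x)$ be the density at $x$ at the terminal time, as predicted $e^{-u}$ time units earlier. It is close to a Feller diffusion with variance rate $2Z_u$. Such a description on logarithmic scales is known for branching models \cite{Kl} and for the nonlinear stochastic heat equation \cite{DG}. Moving $\sqrt Z$ by $\gamma L$ over $L$ levels has probability about $e^{-\gamma^2L}$, and there are about $e^L$ locations. This accounts for Theorems \ref{t:long}, \ref{t:thick} and \ref{t:brw}.

The coefficient in Theorem \ref{t:second} has three parts. Bramson's barrier gives $-3/4$. The It\^o drift of $\sqrt Z$ gives $-1/4$; a correction of this kind appears for cover times in \cite{BK}. Finally, the variance of $Z(x)$ depends on the mass in a smaller neighbourhood of $x$ than $Z(x)$ itself does. Near a peak the smaller neighbourhood is slightly denser, and this gives $+\nu_d$.

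The division of scales into blocks follows \cite{BDG,Dav,Ki}, and the Brownian barrier calculations follow \cite{Br,Rob}. We replace the usual two-point estimates by a bound on the quadratic variation of a sum over locations. This is why the proofs apply to Fleming-Viot processes, which have no branching property.

\subsection{Article Outline}
Section \ref{s:pop} shows that the Feller approximation holds at all locations simultaneously. Section \ref{s:level} counts level sets and proves Theorems \ref{t:long} and \ref{t:thick}. Sections \ref{s:second} and \ref{s:brw} prove Theorems \ref{t:second} and \ref{t:brw}, respectively.

\section{Population processes}\label{s:pop}

\subsection{Martingale problems and scaling}
A \emph{population process} is a continuous process of finite measures $(W_s)_{0\le s\le1}$, with $W_0$ deterministic, for which $W_s(f)-\int_0^sW_r(Af)\dd r$ is a martingale with quadratic variation
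\begin{equation}\label{e:qv}
\int_0^sb_r\big[W_r(f^2)-\kappa W_r(f)^2\big]\dd r.
\end{equation}
Here $b$ is deterministic, and either $\kappa=0$ or $W_s(1)\equiv1/\kappa$. Let $T_r$ be the semigroup of $A$. We use the Green function representation, see \cite[Section II.5]{Pe02} and \cite[Section 2.2]{KL}: for bounded measurable $f$, the process $W_r(T_{s-r}f)$, $r\le s$, is a continuous martingale, with quadratic variation given by \eqref{e:qv} with $T_{s-r}f$ in place of $f$.

For $0<h\le t$, conditionally on the past at time $t-h$,
\begin{equation}\label{e:scale}
W_s(E)=h^{-1}\phi(t)X_{t-h+hs}(h^{1/d}E)
\end{equation}
is a population process with $b_s=\phi(t)/\phi(t-h+hs)$ and $\kappa=h/\phi(t)$. Rescaling a Dawson-Watanabe process in the same way, without the factor $\phi(t)$, gives $b=1$ and $\kappa=0$. These rescalings leave densities unchanged.

We refer to the time $1-e^{-u}$ as \emph{level} $u$, write $\cF_u$ for the past at that time, and always put $\tau=e^{-u}$. Define
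\[
Z_u[g](x)=c_*^{-1}W_{1-\tau}(g^x_\tau),\qquad Z_u=Z_u[p],\qquad H_u=\sup_x\sqrt{Z_u(x)}.
\]
The supremum is attained, and $H$ is continuous. Since $\int p^2=2c_*$, the function $\tilde p=p^2/(2c_*)$ is a probability density. Each $Z(x)$ is a nonnegative martingale with
\begin{equation}\label{e:Z}
\mathrm d\langle Z(x)\rangle=2\tilde Z_u(x)\dd u,\qquad
0\le\tilde Z_u=b_{1-\tau}\big(Z_u[\tilde p]-\tfrac12\kappa\tau Z_u^2\big)\le CZ_u.
\end{equation}
We may \emph{restart} at a stopping level $v$, by conditioning on $\cF_v$ and rescaling with $h=e^{-v}$. The result is a population process with a smaller or equal $\kappa$, whose field is $Z_{v+u}(e^{-v/d}x)$.

Let $L$ be a large parameter. We assume throughout that
\begin{equation}\label{e:H}
\kappa\le C_0,\qquad C_0^{-1}\le b\le C_0,\qquad|b_s-1|\le\omega(1-s+1/L),\qquad H_0\le C_0L,
\end{equation}
where $\omega$ is a fixed increasing function with $\omega(0+)=0$. All estimates are uniform over such processes. The first three conditions survive restarting and decreasing $L$.

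\subsection{Local regularity}
Let $\Lambda$ be the part of the grid $e^{-L/d}\ZZ^d$ in a ball of bounded radius. If $W_0(1)\le e^{C_0L}$, we also allow $\Lambda$ to be the whole grid. Fix an arbitrary $J\ge1$, on which constants may depend. \emph{With high probability} (w.h.p.) means with probability $1-O(e^{-JL})$. Put $k=JL$ and
\[
\nn\xi=\Big(\sum_{x\in\Lambda}\EE|\xi(x)|^k\Big)^{1/k}.
\]
By Markov's inequality, $\sup_\Lambda|\xi|\le e\nn\xi$ w.h.p.

Let $\varrho(x)=(1+|x|)^{-d-1}$. Comparison with the Poisson kernel gives $p\le C\varrho$ and $T_r\varrho_\tau\le C\varrho_{r+\tau}$. If $|f|\le C\varrho^x_\tau$ and $\int f=0$, then
\begin{equation}\label{e:zero}
\|T_rf\|_1+(r+\tau)\|T_rf\|_\infty\le C\Big(\frac\tau{r+\tau}\Big)^{1/4}.
\end{equation}
This is clear for $r\le\tau$. For $r>\tau$, integrate $\|p_r^y-p_r^x\|_1\le C(|y-x|r^{-1/d})^{d/4}$ against $|f(y)|$, and use $\|T_rf\|_\infty\le\|p_{r/2}\|_\infty\|T_{r/2}f\|_1$.

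If $N$ is a continuous local martingale starting at $0$ and $\theta>0$ is constant, the maximal inequality for $\exp(\pm\theta N-\theta^2\langle N\rangle/2)$ gives
\begin{equation}\label{e:mart}
\sup|N|\le\theta\langle N\rangle_\infty+\mathsf e/\theta,\qquad\text{where }\PP(\mathsf e>y)\le2e^{-y}.
\end{equation}

\begin{lemma}\label{l:mom}
Let $|g|\le C\varrho$, $1\le u\le L$ and $0\le v\le w-1\le L-1$. Then
\begin{gather}
\nn{Z_u[g]}+\nn{\textstyle\sup_{[0,L]}Z}\le CL^2,\label{e:m1}\\
\nn{Z_u[g]-Z_u\textstyle\int g}+\nn{c_*^{-1}W_1(g^\cdot_\tau)-Z_u\textstyle\int g}\le C(L^{3/2}+\tau^{1/4}L^2),\label{e:m2}\\
\nn{\textstyle\sup_{[v,w]}|Z-Z_v|}\le CL^{3/2}(w-v)^{1/2}.\label{e:m3}
\end{gather}
The constants depend on $g$ only through $\sup|g|/\varrho$.
\end{lemma}

\begin{proof}
We first prove the bounds in $L^k(\PP)$ for a fixed $x$. Let $s\in\{1-\tau,1\}$, $f=g^x_\tau$, and
\[
N_r=W_r(T_{s-r}f),\qquad V_r=W_r(T_{s-r}|f|),\qquad V^*=\sup_{r\le s}V_r.
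\]
By \eqref{e:H}, every unit ball has $W_0$-mass at most $CL^2$. Hence $V_0\le CW_0(\varrho_1^x)\le CL^2$. Moreover,
\begin{equation}\label{e:dom}
|N|\le V,\qquad\mathrm d\langle N\rangle_r\le C\|T_{s-r}f\|_\infty V^*\dd r.
\end{equation}
Applied to $|f|$, this gives $\langle V\rangle_s\le CLV^*$. Take $\theta$ to be a small multiple of $1/L$ in \eqref{e:mart}. Then $V^*\le2V_0+CL\mathsf e$, so $\|V^*\|_k\le CL^2$. This proves \eqref{e:m1}, since $V=c_*Z(x)$ when $g=p$ and $u=L$. Now \eqref{e:Z} and \eqref{e:mart} with $\theta=(L(w-v))^{-1/2}$ give \eqref{e:m3}.

If $\int g=0$, then \eqref{e:zero} and \eqref{e:dom} give $\langle N\rangle_s\le CV^*$ and
\[
|N_0|\le\sup_yW_0(p^y_{1/4})\,\|T_{s-1/4}f\|_1\le C\tau^{1/4}L^2.
\]
Use \eqref{e:mart} with $\theta=L^{-1/2}$, and apply the result to $g-p\int g$. This bounds the first term of \eqref{e:m2}. For any $g$ and $s=1$, the increment of $N$ over $[1-\tau,1]$ has quadratic variation at most $CV^*$, while $N_{1-\tau}=c_*Z_u[T_1g](x)$. This bounds the second term.

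It remains to sum over $x$. Suppose $V_0<1$. Then $V$ reaches $1$ with probability at most $V_0$. Before that time $|N|\le1$, and after it the preceding estimates apply conditionally. Also $\EE[(V^*)^k;V^*<1]\le\EE(V^*\wedge1)^2\le2V_0$. So each bound on a $k$th moment holds, with a larger $C$, with the extra factor $1\wedge W_0(\varrho_1^x)$. These factors have sum at most $e^{CL}$ over $\Lambda$, and $k\ge L$.
\end{proof}

\begin{lemma}\label{l:reg}
Fix $h,\delta>0$, a level $v\in[\delta L,L]$, and an a.e.\ continuous $g$ with $|g|\le C\varrho$ and $\int g=1$. W.h.p.\ the following hold for all $x\in\Lambda$, with deterministic error bounds and with $C$ independent of $h$.
\begin{itemize}
\item[(R1)] For $u,u'\le L$ with $|u-u'|\le hL$, we have $Z_u(x)\le CL^2$ and $|Z_u(x)-Z_{u'}(x)|\le C\sqrt h\,L^2$.
\item[(R2)] $\int_0^L|\tilde Z_u(x)-Z_u(x)|\dd u=o(L^3)$.
\item[(R3)] For all $y\in\RR^d$ with $|y-x|\le4e^{-v/d}$, both $Z_v[g](y)$ and $c_*^{-1}W_1(g^y_{e^{-v}})$ equal $Z_v(x)+o(L^2)$.
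\end{itemize}
\end{lemma}

\begin{proof}
(R1) follows from \eqref{e:m1} and \eqref{e:m3}. In (R2), levels below $10\log L$ contribute $O(L^2\log L)$. On the other levels $b=1+o(1)$ and $\kappa\tau Z_u^2=o(1)$, so \eqref{e:Z}, \eqref{e:m2} and Minkowski's inequality apply.

For (R3), let $g^+(z)$ and $g^-(z)$ be the supremum and infimum of $g$ on $B(z,1/L)$. Their integrals tend to $1$. Every translate of $g$ by a vector of length at most $4$ lies between the translates of $g^-$ and $g^+$ by a vector from a fixed set of size $O(L^d)$. Apply \eqref{e:m1} and \eqref{e:m2} to these functions. Taking a maximum over $O(L^d)$ functions increases $\nn\cdot$ by a bounded factor.
\end{proof}

\section{Level sets and thick points}\label{s:level}

\subsection{Exponential martingales}
Let $r(u)$ be an affine function with bounded slope $\gamma$ and with $r\ge cL$ on the range considered. Put $\theta_u=\gamma/r(u)$, so that $\theta'=-\theta^2$ and $|\theta|\le C/L$. The exponential martingale of this line, started at level $v$, is
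\[
\cE_w(x)=\exp\Big(\int_v^w\theta_u\dd Z_u(x)-\int_v^w\theta_u^2\tilde Z_u(x)\dd u\Big).
\]
Integration by parts shows that, on the event (R2),
\begin{equation}\label{e:exp}
\log\cE_w(x)=\theta_wZ_w(x)-\theta_vZ_v(x)+o(L)
\end{equation}
for all $x\in\Lambda$ and $v\le w\le L$.

\begin{proposition}\label{p:up}
Fix $a,m>0$, let $x\in\Lambda$, and let $\mathcal R$ be the event \textup{(R2)}. If $a>m$ and $Z_0(x)\le mL^2$, then
\[
\PP(Z_L(x)\ge aL^2,\ \mathcal R)\le(1\wedge Z_0(x))\,e^{-(\sqrt a-\sqrt m)^2L+o(L)}.
\]
If $a<m$ and $Z_0(x)\ge mL^2$, the same bound holds for $\PP(Z_L(x)\le aL^2,\ \mathcal R)$.
\end{proposition}

\begin{proof}
Use the line from $(0,\sqrt mL)$ to $(L,\sqrt aL)$. Start $\cE(x)$ at the first level where $Z(x)\ge1$, which is reached with probability at most $1\wedge Z_0(x)$. On either event, \eqref{e:exp} gives
\[
\log\cE_L(x)\ge\theta_LaL^2-\theta_0mL^2-o(L)=(\sqrt a-\sqrt m)^2L-o(L).
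\]
Apply Markov's inequality conditionally at the starting level.
\end{proof}

\begin{proposition}\label{p:low}
Fix $\eps>0$. Let $a,m\in[C_0^{-2},C_0^2]$ with $(\sqrt a-\sqrt m)^2\le1-\eps$, and suppose $Z_0(x_0)=mL^2$. W.h.p.\ at least $\exp\{(1-(\sqrt a-\sqrt m)^2-\eps)L\}$ points $x\in e^{-L/d}\ZZ^d$ satisfy
\[
|x-x_0|\le\eps,\qquad\big|\sqrt{Z_L(x)}-\sqrt aL\big|\le\eps L.
\]
\end{proposition}

\begin{proof}
Let $\Lambda_u=2^je^{-L/d}\ZZ^d$ with $j=\lfloor(L-u)/(d\log2)\rfloor$. These grids are nested, and the cells of $\Lambda_u$ have volume comparable to $e^{-u}$. We choose a small $\delta$ and then a large integer $K$. Divide $[\delta L,L]$ into $K$ blocks of length $\ell$. We use Lemma \ref{l:reg} in the unit ball about $x_0$, with $h=\delta$ and $h=1/K$, and with $g=p$ at the ends of the blocks.

\emph{Step 1. The first levels.} The function $Z_0$ has Lipschitz constant at most $CL^2$. By (R1), $Z_{\delta L}=(m+O(\sqrt\delta))L^2$ at the points of $\Lambda_{\delta L}$ within distance $\delta$ of $x_0$. By the pigeonhole principle, there is an $\cF_{\delta L}$-measurable integer $r_0$ such that $|\sqrt{Z_{\delta L}}-r_0|\le1$ at $e^{\delta L-o(L)}$ of these points. Let $r$ be the line from $(\delta L,r_0)$ to $(L,\sqrt aL)$. Its slope is $\gamma=\sqrt a-\sqrt m+O(\sqrt\delta)$, so $\gamma^2\le1-\eps/2$ for small $\delta$.

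It suffices to prove the following for each block $[v,w]$. Suppose an $\cF_v$-measurable set of $n\ge e^{\delta L/2}$ points of $\Lambda_v$ satisfies $\sqrt{Z_v}=r(v)+o(L)$. Then w.h.p.\ their cells contain at least $ne^{(1-\gamma^2)\ell-o(L)}$ points of $\Lambda_w$ with $\sqrt{Z_w}=r(w)+o(L)$.

\emph{Step 2. A sum of martingales.} Let $\Gamma$ be the set of points of $\Lambda_w$ in these cells, so that $\#\Gamma\asymp ne^\ell$. By (R3), $\sqrt{Z_v}=r(v)+o(L)$ on $\Gamma$. For $|y-r(v)|\le2\ell$, let $\cE^y(x)$ be the exponential martingale of the line from $(v,r(v))$ to $(w,y)$, started at $v$. Put $S^y=\sum_{x\in\Gamma}\cE^y(x)$.

By \eqref{e:exp} and (R1), every $\cE^y(x)$ stays below $M=e^{CL/\sqrt K}$ on the block, where $C$ does not depend on $K$. Also $\sum_{x\in\Gamma}p^x_\tau\le Ce^w$ for $u\le w$. Hence
\begin{equation}\label{e:S}
\frac{\mathrm d\langle S^y\rangle}{\mathrm du}\le C\theta^2\tau\,W_{1-\tau}\Big(\Big(\sum_{x\in\Gamma}\cE^y(x)p^x_\tau\Big)^2\Big)\le C\theta^2M^2\tau e^w\sum_{x\in\Gamma}Z_u(x)\le CM^2e^\ell\,\#\Gamma.
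\end{equation}
For large $K$ this gives $\langle S^y\rangle_w\le(\#\Gamma)^{3/2}$. The exponential martingale inequality now shows that, for each $\cF_v$-measurable choice of $y$, w.h.p.
\begin{equation}\label{e:conc}
\tfrac12\#\Gamma\le S^y_w\le2\#\Gamma.
\end{equation}

\emph{Step 3. Counting.} Write $z=\sqrt{Z_w(x)}$. By \eqref{e:exp} and a rearrangement,
\[
\log\cE_w^y(x)=\frac{(z-r(v))^2}{\ell}-\frac{r(v)}{\ell}\cdot\frac{(z-y)^2}{y}+O(e_LL)
\]
for a deterministic sequence $e_L\to0$, which we may take to be at least $L^{-1/2}$. Use \eqref{e:conc} for $y=r(w)$ and for $y_\pm=y\pm e_L^{1/3}\ell$. The difference $(z-y)^2/y-(z-y_+)^2/y_+$ increases with $z\ge0$. So $z\ge y_+$ implies
\[
\log\cE^{y_+}_w(x)-\log\cE^y_w(x)\ge c\,e_L^{2/3}\ell-O(e_LL)\to\infty.
\]
Thus the points with $z\ge y_+$ contribute $o(\#\Gamma)$ to $S^y_w$. The same argument with $y_-$ applies to the points with $z\le y_-$. Each remaining point contributes at most $e^{\gamma^2\ell+o(L)}$, so there are at least $\#\Gamma\,e^{-\gamma^2\ell-o(L)}$ of them.
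\end{proof}

\subsection{Starting from low density}
Proposition \ref{p:low} needs a density of order $L^2$ to begin with. The next lemma provides one. Put $\sigma(y)=\inf\{u:H_u\ge y\}$.

\begin{lemma}\label{l:seed}
For all large $K$, all $v>v_K=\log(C_0K^2)$ and all $\iota>0$,
\[
\PP\big(W_1(1)\ge\iota,\ \sigma(y)>v+3y\text{ for some }y\le L\big)\le\frac{CK^2W_0(1)}{\iota(v-v_K)}+Ce^{-K}.
\]
\end{lemma}

\begin{proof}
Let $I_u=\int Z_u(x)^2\dd x$. Before level $\sigma(K)$ we have $I_u\le K^2W_{1-\tau}(1)/c_*$. By \eqref{e:Z}, the drift of $I$ is $b\,(2W_{1-\tau}(1)/c_*-\kappa\tau I_u)$. On $[v_K,\sigma(K)]$ this is at least $cW_{1-\tau}(1)$. The total mass is a martingale, so optional stopping gives
\begin{equation}\label{e:seed}
\EE\big[W_1(1)\,(\sigma(K)\wedge v-v_K)_+\big]\le CK^2W_0(1).
\end{equation}
This bounds the probability that $W_1(1)\ge\iota$ and $\sigma(K)>v$.

Put $\sigma_0=\sigma(K)$ and $\sigma_{j+1}=\sigma_j+H_{\sigma_j}$. As long as $H_{\sigma_j}\le L$, restart at $\sigma_j$. Apply Proposition \ref{p:low} at a point of maximum, with $H_{\sigma_j}$ in place of $L$, and with $m=1$, $\sqrt a=7/4$ and $\eps=1/4$. It gives $H_{\sigma_{j+1}}\ge\frac32H_{\sigma_j}$, except with conditional probability $Ce^{-H_{\sigma_j}}$. So some step fails with probability at most $Ce^{-K}$. If none fails, the first $j$ with $H_{\sigma_j}\ge y$ has $\sigma_j\le\sigma_0+y\sum_{i\ge0}(2/3)^i=\sigma_0+3y$.
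\end{proof}

\begin{proposition}\label{p:sparse}
Suppose $W_0(1)=o(L^2)$, let $\Lambda$ be the whole grid, and fix $a,\eps>0$.

\textup{(i)} Except with probability $O(e^{-cL})$, at most $e^{(1-a+\eps)L}$ points of $\Lambda$ have $Z_L\ge aL^2$.

\textup{(ii)} If $a<1$, there is $\delta>0$ with the following property. Except with probability $O(e^{-L})$, if $\sigma(\delta L)\le4\delta L$, then at least $e^{(1-a-\eps)L}$ points of $\Lambda$ have $|\sqrt{Z_L}-\sqrt aL|\le\eps L$.
\end{proposition}

\begin{proof}
We have $H_0=o(L)$ and $\sum_\Lambda Z_0\le CL^2e^L$. Part (i) follows from Proposition \ref{p:up} with $m$ small, and Markov's inequality. For (ii), restart at $\sigma=\sigma(\delta L)$, where $H_\sigma=\delta L$. Apply Proposition \ref{p:low} at a point of maximum, with $L-\sigma$ in place of $L$ and a smaller $\eps$. The required slope is $\sqrt a+O(\delta)$.
\end{proof}

\subsection{Limit theorems}

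\begin{proof}[Proof of Theorem \ref{t:long}]
We use \eqref{e:scale} with final level $\log h$, which will be $L+O(1)$. The grid cells then have unit volume in the original coordinates. By (R3) with $g=f$, it suffices to prove the assertions for the field $Z$ on the grid, counting points in place of volume.

If $\lambda=0$, take $h=(\phi(t)\wedge t)/2$. The total mass is the constant $\phi(t)/h=o(L^2)$. The uniform convergence theorem for regularly varying functions gives \eqref{e:H}. Apply Lemma \ref{l:seed} with $\iota=W_0(1)$ and $v=\delta L$, and let $t\to\infty$ and then $K\to\infty$. It shows that $\PP(\sigma(\delta L)\le4\delta L)\to1$. Proposition \ref{p:sparse} now gives (i).

If $\lambda>0$, take $h=(1-\eps)t$. Condition \eqref{e:H} holds with constants depending on $\eps$. Since $p$ is bounded and Lipschitz,
\[
\sup_x\Big|\frac{c_*h}{\phi(t)}Z_0(x)-p(x)\Big|\le C\int\big(1\wedge h^{-1/d}|y|\big)X_{\eps t}(\mathrm dy).
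\]
The mean measure of $X_{\eps t}$ is $X_0T_{\eps t}$. So the right side tends to zero in probability as $t\to\infty$ and then $\eps\downarrow0$. In this sense $Z_0/L^2$ is uniformly close to $\lambda p/c_*$. Summing Proposition \ref{p:up} over the grid gives the upper bounds on the level sets, and shows that they are empty when the exponent is negative. Proposition \ref{p:low}, at a point of $O$ where $\lambda p/c_*$ is close to $m_+$ or $m_-$, gives the matching lower bounds. The limits of the supremum and infimum follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:thick}]
Rescale with $h=t$. We obtain one population process, which satisfies \eqref{e:H} for all large $L$. By Lemma \ref{l:seed}, almost surely on $\{\mu\ne0\}$ we have $\sup_y(\sigma(y)-3y)<\infty$.

Apply the Borel-Cantelli lemma along $L\in\eps\mathbb N$ to Proposition \ref{p:sparse} and to (R3), with $g$ the normalized indicator of the unit ball. Interpolate between radii by monotonicity of $\mu(B(x,r))$, and let $\eps\downarrow0$. This proves $\sup_x\Theta(x,r)\to1$. It also shows that a point with $\limsup\Theta\ge a$ lies, for infinitely many $L\in\eps\mathbb N$, in one of at most $e^{(1-a+C\eps)L}$ cells of side $e^{-L/d}$. This gives the upper bound on the dimensions.

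For the lower bound, take levels $u_{j+1}=(1+1/i_j)u_j$, where the integers $i_j\ge3$ increase to infinity and $u_j/i_j\to\infty$. Call $x\in e^{-u_j/d}\ZZ^d$ \emph{good at stage $j$} if
\[
\big|\sqrt{Z_{u_j}(x)}-\sqrt a\,u_j\big|\le u_j/i_j^2.
\]
By Proposition \ref{p:sparse}(i) and (R3), almost surely for large $j$ we have $H_{u_j}\le2u_j$ and there are at most $e^{2u_j}$ good points. Restart at $u_j$ and apply Proposition \ref{p:low} at each good point, with $L=u_j/i_j$, $\eps=i_j^{-2}$, $J=4i_j$, and target height $\sqrt a\,u_{j+1}$. The slope is $\sqrt a+O(1/i_j)$, and the constants depend only on $i_j$. Hence, if $i_j$ increases slowly enough, the following two statements hold.
\begin{itemize}
\item Almost surely for all large $j$, each good point of stage $j$ has at least $e^{(1-a-o(1))(u_{j+1}-u_j)}$ good points of stage $j+1$ within distance $i_j^{-2}e^{-u_j/d}$.
\item The probability that $\mu\ne0$ and stage $j$ has no good point tends to zero. This follows from Proposition \ref{p:sparse}(ii).
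\end{itemize}
So almost surely on $\{\mu\ne0\}$ there is an infinite tree of good points with these offspring numbers. Let $F$ be its set of limit points. Points of stage $j$ are $e^{-u_j/d}$-separated, and their descendants stay within $\frac14e^{-u_j/d}$. The uniform measure on the tree therefore gives mass at most $e^{-(1-a-o(1))u_j}$ to any ball of radius $e^{-u_j/d}$. Since $u_{j+1}/u_j\to1$, the mass distribution principle gives $\dim_HF\ge d(1-a)$.

Finally let $x\in F$, with ancestor $x_j$ at stage $j$. For $L\in\eps\mathbb N\cap[u_j,u_{j+1})$, let $x'$ be a point of $e^{-L/d}\ZZ^d$ nearest to $x$. By (R1), (R3) and the Borel-Cantelli lemma, the quantities
\[
c_*^{-1}W_1(g^x_{e^{-L}}),\qquad Z_L(x'),\qquad Z_{u_j}(x'),\qquad Z_{u_j}(x_j)
\]
differ by $o(L^2)$. The last is $(a+o(1))L^2$. Letting $\eps\downarrow0$ gives $\Theta(x,r)\to a$ on $F$.
\end{proof}

\section{The second-order term}\label{s:second}

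In this section we assume, besides \eqref{e:H}, that $W_0(1)\le C_0$ and $|b_s-1|\le C_0(1-s)$. Write $\nu=\nu_d$.

\begin{proposition}\label{p:second}
For all $\eps,\iota>0$, uniformly over such processes,
\[
\PP\big(W_1(1)\ge\iota,\ |H_L-L+(1-\nu)\log L|>\eps\log L\big)\to0.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:second}]
In case (i), use \eqref{e:scale} with terminal time $t+1$ and $h=\phi(t)/2$. Time $t$ is then level $\log h=L+O(1)$, and $\phi(t+1)/\phi(t)=1+O(1/t)$. In case (ii), take both the terminal time and $h$ equal to $t+\tau$. Time $t$ is level $\log(h/\tau)=L+O(1)$. Apply Proposition \ref{p:second}. For the Dawson-Watanabe process, use continuity of the total mass and let $\iota\downarrow0$.
\end{proof}

\subsection{A corrected field}
Let $\mathcal S$ be the Schwartz class if $d=2$. If $d=1$, let it be the class of rational functions that are $O(x^{-2})$ and have poles only at $\pm i$. In both cases $\mathcal S$ contains $p$ and consists of functions that are $O(\varrho)$. It is closed under products, differentiation and the operator
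\[
\cL g=Ag+d^{-1}\operatorname{div}(xg).
\]
Note that $\int\cL g=0$ and $\cL p=0$. For $g,h\in\mathcal S$ and fixed $x$, the martingale problem shows that
\begin{equation}\label{e:semi}
Z[g]\text{ has drift }Z[\cL g],\qquad\frac{\mathrm d\langle Z[g],Z[h]\rangle}{\mathrm du}=b\big(c_*^{-1}Z[gh]-\kappa\tau Z[g]Z[h]\big).
\end{equation}
Define $\chi\in\mathcal S$ by
\[
\chi=-\partial_sp_s\big|_{s=1}=\tilde p-p\quad(d=1),\qquad\chi=\int_0^1(p_{1-r/2}-p_1)\frac{\mathrm dr}r\quad(d=2).
\]
We have $\cL p_s=(1-s)\partial_sp_s$ and $\int p\,p_s=4c_*/(1+s)$. Also $\tilde p=p_{1/2}$ when $d=2$. It follows that
\begin{equation}\label{e:chi}
\int\chi=0,\qquad\cL\chi=p-\tilde p,\qquad\int p\chi=2c_*\nu.
\end{equation}

\begin{lemma}\label{l:unif}
For $g\in\mathcal S$ there is $C$ such that, with probability $1-O(e^{-j})$,
\begin{equation}\label{e:unif}
Z_u(x)\le Cu^2,\qquad\big|Z_u[g](x)-Z_u(x)\textstyle\int g\big|\le Cu^{3/2}\qquad\text{for all }x\in\RR^d
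\end{equation}
holds at every level $u\ge j$.
\end{lemma}

\begin{proof}
It suffices to treat $u\in[j,j+1]$. Use Lemma \ref{l:mom} with $L=j+1$ on the whole grid, and put $\bar g=g-p\int g$. By Sobolev's inequality, the supremum of $|Z_u[\bar g]|$ over a cell is at most $C$ times the sum of the cell averages of $|Z_u[h]|$, where $h=\partial^\beta\bar g$ and $|\beta|\le d$. Each $h$ and each $\cL h$ has integral zero.

Decompose $Z_u[h]$ by \eqref{e:semi} into its value at level $j$, its drift and its martingale part $N$. The first two have norm $\nn\cdot$ at most $Cj^{3/2}$, by \eqref{e:m2}. For the third use $\|\sup|N|\|_k\le C\sqrt k\,\|\langle N\rangle\|_{k/2}^{1/2}$ (see \cite{BY}), with $J=2$, together with \eqref{e:m1} for $h^2$. This also gives $Cj^{3/2}$. These bounds are uniform over translations within a cell, so Minkowski's and Markov's inequalities give the second estimate. The first follows in the same way with $p$ in place of $\bar g$.
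\end{proof}

Put $u_0=K\log L$, where $K$ is a large constant chosen below. Let $\zeta$ be the first level $u\ge u_0$ at which \eqref{e:unif} fails for one of $\tilde p$, $\chi$, $p\chi$, $\chi^2$, $\partial_ip$, $\partial_i\chi$. Then $\PP(\zeta<\infty)\to0$. We work conditionally on $\cF_{u_0}$, on the event $\{\zeta>u_0\}$. Define
\[
\theta_u=\frac1{u+2\nu\log u},\qquad Y_u=\theta_uZ_u+\theta_u^2Z_u[\chi],\qquad\delta_u=\frac{\log u}u+\frac{|Z_u[\tilde p-p]|}{u^2}.
\]
For fixed $x$, let $N$ be the martingale part of $Y$, and write $\mathrm d\langle N\rangle=\varsigma^2\dd u$. For $u_0\le u\le\zeta$, we have $\delta_u\le Cu^{-1/2}$ and
\begin{gather}
Y=\theta Z+O(u^{-1/2}),\qquad\tau^{1/d}|\nabla Y|\le Cu^{1/2},\qquad\tfrac12\varsigma^2=Y/u+O(\delta_u)=O(1),\label{e:Y1}\\
\mathrm dY=\mathrm dN-\tfrac12\varsigma^2\dd u+O(u^{-3/2})\dd u.\label{e:Y2}
\end{gather}
These constants do not depend on $K$. Formula \eqref{e:Y1} follows directly from \eqref{e:semi} and \eqref{e:unif}. For \eqref{e:Y2}, the terms involving $\kappa$ and $b-1$ are exponentially small in $u$. Apart from these, \eqref{e:chi} shows that the drift of $Y$ plus $\frac12\varsigma^2$ equals
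\[
(\theta'+\theta^2+2\nu\theta^3)Z+\frac{\theta^3}{c_*}\Big(Z[p\chi]-Z\!\int\! p\chi\Big)+2\theta\theta'Z[\chi]+\frac{\theta^4}{2c_*}Z[\chi^2].
\]
The first coefficient is $O(u^{-4}\log u)$, so each term is $O(u^{-3/2})$.

By \eqref{e:Y1} and the definition of $\theta_L$, Proposition \ref{p:second} amounts to the statement
\begin{equation}\label{e:goal}
\sup_xY_L(x)=L-(2+o(1))\log L
\end{equation}
in probability on $\{W_1(1)\ge\iota\}$.

\subsection{Brownian motion along a peak}
Put $w_u=\frac12(u_0/u)^{1/3}$ and
\[
\zeta^x=L\wedge\zeta\wedge\inf\{u\ge u_0:|Y_u(x)/u-1|\ge w_u\}.
\]
Before $\zeta^x$, $\varsigma=\sqrt2+O(w_u)$ and $\varsigma$ is bounded away from zero. Let $B^x_u=\int_{u_0}^u\varsigma^{-1}\dd N$ up to $\zeta^x$. Continue it with the increments of an auxiliary Brownian motion, independent for different $x$. Then $B^x$ is a standard Brownian motion starting at level $u_0$. Define
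\begin{gather*}
R_u=\sqrt{uY_u},\qquad\Xi_u=R_u-R_{u_0}-\frac{B_u^x}{\sqrt2}+\frac14\log\frac u{u_0},\\
G(x)=\sup_{|y-x|\le2e^{-L/d}}e^{-L/d}|\nabla Y_L(y)|.
\end{gather*}

\begin{lemma}\label{l:spine}
Fix $x$ with $\zeta^x>u_0$. Let $\QQ$ be obtained by a Girsanov transformation that gives $B^x$ a bounded predictable drift $\gamma$, where $\gamma_u=\sqrt2+O(w_u)$ before $\zeta^x$. With $\QQ$-probability at least $1-L^{-20}$,
\begin{equation}\label{e:spine}
\sup_{u_0\le u\le\zeta^x}|\Xi_u|+G(x)\one_{\{\zeta^x=L\}}\le C_K\sqrt{\log L}.
\end{equation}
\end{lemma}

\begin{proof}
Let $|g|\le C\varrho$, $\int g=0$ and $2u_0\le u\le L$. Then $Z_u[g](x)$ is the final value of the $\PP$-martingale
\[
v\mapsto c_*^{-1}W_{1-e^{-v}}(T_{e^{-v}-\tau}\,g^x_\tau),\qquad u_0\le v\le u.
\]
By \eqref{e:zero} and \eqref{e:unif}, its initial value is $O(u_0^2e^{-(u-u_0)/4})=O(1)$. Before $\zeta$ its variance rate is at most $Cu^2e^{-(u-v)/4}$. Its drift under $\QQ$ is at most $|\gamma|$ times the square root of this rate, so the total drift is $O(u)$. Let $k=21\log L$. By \eqref{e:mart},
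\begin{equation}\label{e:tilt}
\big\|Z_u[g](x)\one_{\{u\le\zeta\}}\big\|_{L^{2k}(\QQ)}\le Cu\sqrt{\log L}.
\end{equation}
Apply this at $u=L$ to translates of derivatives of $p$ and $\chi$. Sobolev's inequality then bounds the $L^k(\QQ)$-norm of the second term of \eqref{e:spine} by $C\sqrt{\log L}$. Using \eqref{e:unif} for $u\le2u_0$, we also obtain
\begin{equation}\label{e:delta}
\big\|\delta_u\one_{\{u\le\zeta\}}\big\|_{L^{2k}(\QQ)}\le C_K\frac{\sqrt{\log L}+\log u}u,\qquad u_0\le u\le L.
\end{equation}

Before $\zeta^x$, put $q=\varsigma\sqrt{u/(2Y)}=1+O(\delta_u)$. It\^o's formula and \eqref{e:Y2} give
\[
\mathrm dR=\frac q{\sqrt2}\dd B^x+\Big(\frac R{2u}(1-q^2)-\frac{q^2}{4R}+O(u^{-3/2})\Big)\dd u.
\]
Since $R/u=1+O(w_u)$ and $1/u\le\delta_u\le Cu^{-1/2}\le w_u$, it follows that
\[
\mathrm d\Xi=\frac{q-1}{\sqrt2}\,(\mathrm dB^x-\gamma\dd u)+O(w_u\delta_u)\dd u.
\]
By \eqref{e:delta} and Minkowski's inequality, the integrals of $w_u\delta_u$ and $\delta_u^2$ up to $\zeta^x$ have $L^k(\QQ)$-norms $O(\sqrt{\log L})$ and $O(1)$. By \eqref{e:mart}, $\sup|\Xi|$ has norm $O(\sqrt{\log L})$. Markov's inequality finishes the proof.
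\end{proof}

Put $\ell=L-u_0$ and $\hat B^x_u=B^x_u-\sqrt2(u-u_0)$. We shall use a consequence of the reflection principle. The transition density from $y$ to $z$ in time $s$ of Brownian motion killed at zero is at most $Cyzs^{-3/2}$, and it is of this order when $0<y,z\le\sqrt s$.

\subsection{The upper bound}
Let $\sigma^x$ be the first level $u\ge u_0$ with $Z_u(x)\ge1$. Define the submartingale
\[
\cM_u(x)=\one_{\{\sigma^x\le u\wedge\zeta\}}\exp\Big(Y_{\sigma^x}+N_{u\wedge\zeta}-N_{\sigma^x}-\tfrac12\int_{\sigma^x}^{u\wedge\zeta}\varsigma^2\Big).
\]
By \eqref{e:Y2}, $\cM_u(x)\asymp e^{Y_u(x)}$ when $\sigma^x\le u\le\zeta$. If $Z_{u_0}(x)<1$, then $\sigma^x$ is finite with probability at most $Z_{u_0}(x)$, and $Y_{\sigma^x}\le1$ when $\sigma^x\le\zeta$. Hence
\[
\int\EE\cM_L(x)\dd x\le\mathcal I:=\int_{\{Z_{u_0}\ge1\}}e^{Y_{u_0}}\dd x+e\int Z_{u_0}\dd x.
\]
The last integral is bounded in probability, and so is the volume of $\{Z_{u_0}\ge1\}$. Proposition \ref{p:sparse}(i) and (R3), at level $u_0$, show that $\{Z_{u_0}\ge au_0^2\}$ has volume at most $e^{-(a-o(1))u_0}$ for each $a>0$. Also $Y_{u_0}\le Z_{u_0}/u_0+1\le Cu_0$. Therefore $\mathcal I\le L^{o(1)}$ in probability.

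\emph{Step 1. A barrier.} By Doob's inequality, $\sup_{u\le L}\int\cM_u\dd x\le L$ with probability tending to one. By \eqref{e:Y1}, $Y_u$ varies by at most $1$ on any ball of volume $ce^{-u}/u$. So the event
\[
\mathcal B=\{\zeta>L,\ Y_u(x)\le u+3\log L\text{ for all }x\text{ and all }u\in[u_0,L]\}
\]
has probability tending to one.

\emph{Step 2. Removing atypical points.} Fix $\eps\in(0,1)$ and put
\[
E=\{x:Y_L(x)\ge L-(2-\eps)\log L\}.
\]
Call $x\in E$ \emph{typical} if $\zeta^x=L$ and \eqref{e:spine} holds. Fix $x$ and tilt the law by $\cM_L(x)$, normalized. Between $\sigma^x$ and $\zeta$, formulas \eqref{e:Y1} and \eqref{e:Y2} show that $Y_u/u$ then has drift $O(u^{-3/2})$ and variance rate $O(u^{-2})$. Its oscillation on $[2^iu_0,2^{i+1}u_0]$ exceeds $2^{-i/3}/100$ with probability at most $2\exp(-c2^{i/3}u_0)$. For large $K$, outside an event of tilted probability $L^{-20}$, we therefore have on $\{\zeta>L\}$
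\[
|Y_u/u-Y_L/L|\le w_u/2\qquad(\sigma^x\le u\le L).
\]
On $\mathcal B\cap\{x\in E\}$ this forces $\sigma^x=u_0$ and $\zeta^x=L$. On that event the tilt is the one of Lemma \ref{l:spine} with $\gamma=\varsigma\one_{\{u<\zeta^x\}}$. Moreover $\cM_L(x)\ge ce^LL^{-2}$ on $\mathcal B\cap\{x\in E\}$. So the expected volume, on $\mathcal B$, of the atypical points is at most $Ce^{-L}L^{-18}\mathcal I$.

\emph{Step 3. Counting typical points.} On $\mathcal B$, a typical point satisfies $\hat B^x_u\le C\log L$ for all $u\le L$, and
\[
\hat B^x_L\ge y_x:=\sqrt2\Big(u_0-R_{u_0}-\big(\tfrac34-\tfrac\eps2+o(1)\big)\log L\Big),\qquad|y_x|\le C\log L.
\]
By the Cameron-Martin formula and the reflection principle, this has probability at most
\[
Ce^{-\ell-\sqrt2y_x}L^{-3/2}\log^3L\le e^{-L}e^{Y_{u_0}(x)}L^{-\eps+o(1)},
\]
where we used $2R_{u_0}\le u_0+Y_{u_0}$. Integrate over $x$ and combine with Step 2. With probability tending to one, $|E|\le e^{-L}L^{-\eps/2}$ and the atypical points have volume at most $e^{-L}L^{-2}$.

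\emph{Step 4. The supremum.} Suppose that these bounds hold and that $Y_L(x)\ge L-(2-\eps)\log L+1$ for some $x$. By \eqref{e:Y1}, $E$ contains a ball about $x$ of volume $ce^{-L}/L$. This ball contains a typical point. The bound on $G$ at that point shows that $E$ contains a ball about $x$ of volume $ce^{-L}/\log L$, which is a contradiction. This proves the upper bound in \eqref{e:goal}.

\subsection{The lower bound}
Fix a small $\eps>0$. Apply Lemma \ref{l:seed}, Proposition \ref{p:sparse}(ii) and (R3) at level $u_0$. On $\{W_1(1)\ge\iota\}$, outside an event of vanishing probability, the set $\{|R_{u_0}-u_0|\le\eps u_0\}$ contains at least $n_L$ disjoint cells of volume $e^{-u_0}$, for a deterministic $n_L\to\infty$. Let $\Gamma$ be the set of points of $e^{-L/d}\ZZ^d$ in $n_L$ such cells. It is $\cF_{u_0}$-measurable and $\#\Gamma\asymp n_Le^\ell$.

\emph{Step 1. Correlations.} Let $(h^x)_{x\in\Gamma}$ be predictable. Before $\zeta^x$, the test function that drives $B^x$ is bounded by $Cu^{-1}\varrho^x_\tau$. We have $\sum_{x\in\Gamma}\varrho^x_\tau\le Ce^L$, and $W_{1-\tau}(\varrho^x_\tau)\le Cu^2$ before $\zeta$. The auxiliary Brownian motions are independent. So \eqref{e:qv} and the Cauchy-Schwarz inequality give
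\begin{equation}\label{e:schur}
\frac{\mathrm d}{\mathrm du}\Big\langle\sum_{x\in\Gamma}\int h^x\dd B^x\Big\rangle\le Ce^{L-u}\sum_{x\in\Gamma}(h^x_u)^2.
\end{equation}

\emph{Step 2. A second moment.} Put $\beta=\sqrt2-\frac3{2\sqrt2}\frac{\log\ell}\ell$ and
\[
F_x=\{B^x_{u_0+s}\le\beta s+1\text{ for all }s\le\ell,\ B^x_L\ge\beta\ell\}.
\]
The Cameron-Martin formula and the reflection principle give $\PP(F_x)\asymp e^{-\beta^2\ell/2}\ell^{-3/2}\asymp e^{-\ell}$.

Let $\pi_s$ be the conditional probability of $F_x$ given $B^x$ up to level $u_0+s$, and put $m(s)=\EE\pi_s^2$. If the path has stayed below the barrier and is at distance $y$ from it, then
\[
\pi_s\le Ce^{-\beta^2(\ell-s)/2}(1+y)e^{-\beta y}(1+\ell-s)^{-3/2}.
\]
Integrating its square in the same way gives
\[
m(s)\le Ce^{-\beta^2(2\ell-s)/2}(1+s)^{-3/2}(1+\ell-s)^{-3}.
\]
By convexity, $\ell^{(\ell-s)/\ell}\le1+\ell-s$. Hence
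\[
\int_0^\ell e^{\ell-s}m(s)\dd s\le Ce^{-\ell}\int_0^\ell\frac{\ell^{3/2}\dd s}{(1+s)^{3/2}(1+\ell-s)^{3/2}}\le Ce^{-\ell}.
\]
By martingale representation, $\one_{F_x}=\PP(F_x)+\int h^x\dd B^x$, where $\EE(h^x_{u_0+s})^2=m'(s)$. Now \eqref{e:schur} and integration by parts give
\[
\operatorname{Var}\Big(\sum_{x\in\Gamma}\one_{F_x}\Big)\le C\,\#\Gamma\int_0^\ell e^{\ell-s}m'(s)\dd s\le C\,\#\Gamma\,e^{-\ell}\le Cn_L.
\]
The mean of the sum is of order $n_L$. So some $F_x$ occurs, with probability tending to one.

\emph{Step 3. Return to the field.} Fix $x\in\Gamma$ and let $\QQ$ give $B^x$ the drift $\sqrt2$. For large $K$, outside an event of $\QQ$-probability $2L^{-20}$, \eqref{e:spine} holds and $|\hat B^x_u|\le uw_u/10$ for all $u\in[u_0,L]$. On $F_x$ we have $\mathrm d\PP/\mathrm d\QQ\le Ce^{-\ell}L^{3/2}$. So the expected number of $x\in\Gamma$ for which $F_x$ occurs and one of these bounds fails is $o(n_L)$. By the variance bound, of order $n_L$ of the events $F_x$ occur. With probability tending to one, we thus have $\zeta=\infty$ and some $x$ satisfies $F_x$ and both bounds.

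For this $x$, the definition of $\Xi$ gives $|R_u-u|\le uw_u/5$ up to $\zeta^x$. This forces $\zeta^x=L$. Consequently
\[
R_L\ge(1-\eps)u_0+\frac{\beta\ell}{\sqrt2}-\frac14\log L-O(\sqrt{\log L})=L-(1+\eps K+o(1))\log L.
\]
The constant $K$ does not depend on $\eps$, and $Y_L=R_L^2/L$. Letting $\eps\downarrow0$ completes the proof of \eqref{e:goal} and of Proposition \ref{p:second}. \qed

\section{Critical branching random walk}\label{s:brw}

\subsection{Martingale estimates for particles}
In this section $c_*=c_{\eta,\Sigma}$. Let $P_j$ be the $j$-step transition function of the walk, $P_j^x=P_j(\cdot-x)$, and let $P$ be the one-step operator. Consider $n$ generations from an arbitrary finite configuration, and let $L\le\log n$.

Let $W_{k/n}$ put mass $1/n$ at the position, divided by $\sqrt n$, of each particle of generation $k$. Replace Lebesgue measure by mass $1/n$ at each site of $\ZZ^2/\sqrt n$, and $p_{j/n}$ by $nP_j(\sqrt n\,\cdot)$. In lattice coordinates, the field at generation $k$ is then
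\[
Z^{(k)}(x)=c_*^{-1}U_k(P^x_{n-k}),
\]
and its level is $\log(n/(n-k))$. We round levels to these values, and grids to nested sublattices. This changes levels by $O(1)$ and cell volumes by bounded factors.

The local limit theorem and its difference estimates \cite[Chapter 2]{LL} give the kernel bounds used above: $p_\tau\le C\varrho_\tau$, $\|p_\tau^x-p_\tau^y\|_1\le C|x-y|\tau^{-1/2}$, and $p_1\ge c$ on the unit ball for large $n$. They also give $\eta P_{2j}(0)\sim2c_*/j$ and $P_{2j}(0)-P_{2j+2}(0)=o(1/j)$.

We reveal the families of each generation one at a time. A parent at $y$ with $\mathsf n$ children at $y_1,\dots,y_{\mathsf n}$ contributes $\xi(g)=\sum_ig(y_i)-Pg(y)$ to the martingale with test function $g$. Since the steps have finite range,
\begin{equation}\label{e:family}
|\xi(g)|\le C(1+\mathsf n)P|g|(y),\qquad\EE\xi(g)^2=\eta(Pg)^2+P(g^2)-(Pg)^2.
\end{equation}
For small $\|g\|_\infty$, the function $\psi(g)=\log\EE e^{\xi(g)}$ of the parent's position therefore satisfies
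\begin{equation}\label{e:psi}
0\le\psi(g)=\tfrac12\EE\xi(g)^2+O\big(\|g\|_\infty^2P|g|\big)\le C\|g\|_\infty P|g|.
\end{equation}
We now give the four changes that Sections \ref{s:pop} and \ref{s:level} require.

\emph{(a) Moments.} By \eqref{e:psi}, inequality \eqref{e:mart} holds for a martingale with test functions $g_k$ if $\theta\sup_k\|g_k\|_\infty$ is small and $\langle N\rangle$ is replaced by $C\sum_k\|g_k\|_\infty U_k(P|g_k|)$. This is the discrete form of \eqref{e:dom}. In the proof of Lemma \ref{l:mom}, $\theta=O(L^{-1/2})$, and the test functions are bounded in lattice units because $\tau\ge1/n$. So the lemma holds for any set $\Lambda$ of at most $e^{CL}$ sites, and the last paragraph of its proof is not needed.

We obtain (R1), also while a generation is being revealed. We need (R3) only to compare $Z$ at two sites of $\Lambda$, and to compare $Z_L(x)$ with $U_n(x)/c_*$ when $L=\log n$. Both follow from \eqref{e:m2}, with a union bound over pairs of sites.

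\emph{(b) Exponential martingales.} Write $\theta_k$ for the value of $\theta$ at generation $k$, and $j=n-k$. Define
\[
\log\cE(x)=\sum_k\Big[\theta_k\big(Z^{(k+1)}(x)-Z^{(k)}(x)\big)-U_k\big(\psi(\theta_kP^x_{j-1}/c_*)\big)\Big].
\]
This is the logarithm of a martingale. By \eqref{e:family}, the function $j\,\EE\xi(P^x_{j-1})^2$ is bounded by $CP^x_j$, and its sum over sites tends to $2c_*$ as $j\to\infty$. Apply \eqref{e:m2} to this function, and use \eqref{e:psi} and Minkowski's inequality. W.h.p., for all $x\in\Lambda$,
\[
\sum_k\Big|U_k\big(\psi(\theta_kP^x_{j-1}/c_*)\big)-\theta_k^2Z^{(k)}(x)/j\Big|=o(L),
\]
uniformly over $|\theta_k|\le C/L$. Since $\theta_k-\theta_{k+1}=\theta_k^2/j+O(L^{-2}j^{-2})$, summation by parts gives \eqref{e:exp}. Starting $\cE$ at level $0$, we obtain Proposition \ref{p:up} without the factor $1\wedge Z_0(x)$.

\emph{(c) The concentration estimate \eqref{e:conc}.} Stop $S^y$ when some $\cE^y(x)$ exceeds $M$ or some $Z(x)$, $x\in\Gamma$, exceeds $CL^2$. By \eqref{e:exp}, (R1) and $\psi\ge0$, w.h.p.\ this does not happen. Before stopping, a family whose parent is at $z$ changes $S^y$ by at most
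\[
CML^{-1}(1+\mathsf n)e^{C\mathsf n/L}\sum_{x\in\Gamma}P^x_j(z).
\]
The last sum is at most $Ce^w/n\le C$, and the block has at most $ne^{-v}$ generations. As in \eqref{e:S}, for each fixed $q\ge2$ the conditional $q$th absolute moments of the increments therefore add up to at most $C_qM^qe^\ell\,\#\Gamma$. Rosenthal's inequality for martingales bounds the $q$th moment of the total increment by $C_q(M^2e^\ell\,\#\Gamma)^{q/2}\le C_q(\#\Gamma)^{3q/4}$. So the stopped sum violates \eqref{e:conc} with probability at most $C_q(\#\Gamma)^{-q/4}$. This is $O(e^{-JL})$ for large $q$, and Proposition \ref{p:low} follows.

\emph{(d) The estimate \eqref{e:seed}.} Let $\Phi(z)=z^2$ on $[0,2K^2]$, continued linearly with slope $4K^2$. Then $\sum_x\Phi(Z^{(k)}(x))$ is a submartingale with mean at most $CK^2U_0(1)$. Before $\sigma(K)$, the increment $\xi$ of $Z(x)$ over one generation has conditional variance $s\le CK^2$. By \eqref{e:family}, its conditional fourth moment is at most $3s^2+Cs$. For large $K$, the expected increase of $\Phi(Z(x))$ is therefore at least
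\[
\EE(\xi^2\wedge K^4)\ge s-K^{-4}\EE\xi^4\ge s/2.
\]
The variances add up over $x$ to at least $cU_k(1)/(n-k)$. Summing over generations gives \eqref{e:seed} for $v\le L$. The rest of the proof of Lemma \ref{l:seed} is unchanged for $v+3y\le L$.

Finally, Proposition \ref{p:sparse}(ii) holds when $L=\log n$ and the initial particles are within distance $Cn$ of the origin. Indeed, we may then take $\Lambda$ to contain all reachable sites. The equality $H_\sigma=\delta L$ is replaced by $\delta L\le H_\sigma\le C\delta^{1/4}L$, which follows from (R1).

\subsection{Limit theorem}
\begin{proof}[Proof of Theorem \ref{t:brw}]
By Kolmogorov's estimate, the probability of survival to generation $n$ is asymptotic to $2/(\eta n)$. By Yaglom's theorem, $U_n(1)/n$ conditioned on survival converges in law to an exponential variable. Condition first on survival to generation $\lfloor n/2\rfloor$. An event whose probability tends to zero under this conditioning also has vanishing probability given survival to generation $n$.

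Apply the preceding subsection to the remaining $\lceil n/2\rceil$ generations, with $L=\log\lceil n/2\rceil$. The rescaled initial mass is tight, so $H_0=o(L)$ in probability. By (R3), $U_n(x)/c_*=Z_L(x)+o(L^2)$ at all reachable sites.

By the first moment formula, except with probability $o(1/n)$ no particle of generation $n$ is farther than $\sqrt n\log n$ from the origin. Sum Proposition \ref{p:up}, with $m$ small, over the remaining $O(n\log^2n)$ sites. With probability tending to one, at most $n^{1-a+\eps}$ sites have $U_n(x)\ge ac_*\log^2n$. In particular there are none if $a>1$.

For the lower bound, Lemma \ref{l:seed} and Proposition \ref{p:sparse}(ii) give at least $n^{1-a-\eps}$ such sites when $a<1$. This holds on $\{U_n(1)\ge\iota n\}$, outside an event of vanishing probability. Let $\iota\downarrow0$ and use Yaglom's theorem. Taking $a$ close to $1$ gives the limit of the maximum.
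\end{proof}

\end{document}
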